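\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Kbar}{{\overline{K}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ord}{ord}
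\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Uniform bounds on twists of $X(p)$]{Uniform bounds for rational points on twists of $X(p)$ from the $abc$ inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Modular curves, congruent elliptic curves, uniformity, Bombieri--Lang conjecture}
\subjclass[2020]{Primary 11G30, 11G05. Secondary 11G18, 14G05, 14G12}

\begin{abstract}
Let $p$ be a prime. The elliptic curves with a given $p$-torsion module are parametrized by two twists of the modular curve $X(p)$. We deduce from the $abc$ inequality that, for every $p\geq 11$, the number of rational points on a twist of $X(p)$ is bounded independently of the twist. No hypothesis on Mordell--Weil ranks is made, and the same holds for every curve whose automorphisms have few fixed points. From the same inequality we deduce the Bombieri--Lang conjecture for the surfaces parametrizing pairs of $p$-congruent elliptic curves, for every $p\geq 29$.

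We apply these results to counterexamples to the Hasse principle of the form $X_E^-(p)$, and to the number of trinomials $x^n+ax+b$ that define a given number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$ and let $p\geq 7$ be a prime. An elliptic curve $E'/K$ is \emph{$p$-congruent} to $E$ if $E[p]\simeq E'[p]$ as Galois modules. Such an isomorphism gives a $K$-point on one of two twists $X_E^+(p)$ and $X_E^-(p)$ of $X(p)$, according to its effect on the Weil pairing. For $K=\Q$, Freitas and Mocanu~\cite{FM} determined when $X_E^-(p)$ has local points. Their conclusions about its global points, for a general~$E$, rest on the Frey--Mazur conjecture, which predicts that $p$-congruent curves over~$\Q$ are isogenous once $p>17$. We study the global points of all twists at once.

\begin{question}\label{Q}
Fix $p$. Is the number of elliptic curves that are $p$-congruent to $E$ bounded independently of $E$? Do the $p$-congruent pairs $(E,E')$ lie in finitely many one-parameter families, up to twist?
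\end{question}

The first part is a case of the uniformity problem for rational points on curves. Caporaso, Harris and Mazur~\cite{CHM} solved that problem assuming the Bombieri--Lang conjecture for varieties of arbitrary dimension. The known bounds involve the Mordell--Weil rank of the Jacobian. They either grow with the rank, as in Silverman~\cite{Silverman} for twists and Dimitrov--Gao--Habegger~\cite{DGH} in general, or require it to be small, as in Stoll~\cite{Stoll} and Katz--Rabinoff--Zureick-Brown~\cite{KRZ}. The Frey--Mazur conjecture is silent for $p=11,13,17$, where non-isogenous congruent curves do exist; for $p=11$ and $13$ they form infinite families~\cite{Fisher11,Fisher13,Fisher17}. The second part is the Bombieri--Lang conjecture for the modular diagonal quotient surfaces of Kani and Schanz~\cite{KS}. These have irregularity zero, so Faltings' theorem on subvarieties of abelian varieties does not apply to them.

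We show that, outside a short list of small primes, both parts follow from a one-dimensional statement. We say that \emph{$abc$ holds over $K$} if, for every $\eps>0$,
\begin{equation}\label{eq:abc}\tag{$abc$}
 (1-\eps)\,h(t)\;\leq\;\frac{1}{[K:\Q]}\sum_{u}\log N(u)+O_{K,\eps}(1)
 \qquad\text{for all } t\in K\setminus\{0,1\}.
\end{equation}
Here $h$ is the absolute logarithmic height and $u$ runs over the finite places of $K$ at which $t$ reduces to $0$, $1$ or $\infty$. Over $\Q$ this is the inequality $c\ll_\eps\rad(abc)^{1+\eps}$ of Masser and Oesterl\'e. OpenAI has recently released a Lean formalization of an effective $abc$ theorem~\cite{OAI}. We know this work only through its citation in~\cite{Brocard} and have not checked its statement or proof, so we keep \eqref{eq:abc} as an explicit hypothesis. It is the only one. It was known to imply the finiteness of the set of rational points on each single curve (Elkies~\cite{Elkies}), and the Frey--Mazur statement for a single $E/\Q$ and $p$ large in terms of~$E$ (see Frey~\cite{Frey}).

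Our first result answers the first part of Question~\ref{Q} for all $p\neq 7$.

\begin{theorem}\label{thm:MAIN}
Assume that $abc$ holds over $K$, and let $p\geq 11$ be a prime. There is a constant $B(K,p)$ such that every twist $X'/K$ of $X(p)$ satisfies
\[
 \#X'(K)\leq B(K,p).
\]
Moreover, all but finitely many twists satisfy the bound in Table~\ref{table:main}.
\end{theorem}

\begin{table}[h!]
\centering
\begin{tabular}{|c||c|}
\hline
$p$ & Upper bound for $\#X'(K)$\\ \hline
$11$ & $150$\\ \hline
$13\leq p\leq 41$ & $(p^2-1)(p-6)/12$\\ \hline
$p\geq 43$ & $2p\log p$\\ \hline
\end{tabular}
\vspace{3mm}
\caption{Bounds valid for all but finitely many twists of $X(p)$ over $K$.}\label{table:main}
\end{table}

\begin{corollary}\label{cor:congruent}
Under the same assumptions, every elliptic curve over $K$ is $p$-congruent to at most $2B(K,p)$ elliptic curves over $K$, up to isomorphism.
\end{corollary}

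The uniform bound holds well beyond modular curves. Let $\sigma\neq 1$ be an automorphism of order $e_\sigma$ of a curve. At a fixed point $x$ it acts on the tangent line by $\exp(2\pi i\,m_x(\sigma)/e_\sigma)$ for a unique integer $1\leq m_x(\sigma)<e_\sigma$. We put
\[
 \Sigma(\sigma):=\sum_{x\in\Fix(\sigma)}\frac{1}{m_x(\sigma)}\;\leq\;\#\Fix(\sigma).
\]

\begin{theorem}\label{thm:general}
Assume that $abc$ holds over $K$. Let $X/K$ be a curve of genus $g\geq 2$ such that
\begin{equation}\label{eq:few}
 (e_\sigma-1)\,\Sigma(\sigma)<g-1
\end{equation}
for all $\sigma\neq1$ in $\Aut(X_\Kbar)$. Then $\#X'(K)$ is bounded as $X'$ runs over the twists of $X$.
\end{theorem}

The proof uses the primes at which the twist is ramified in two opposite ways. On the one hand, \eqref{eq:abc} bounds the height of every rational point in terms of these primes. This is Elkies' argument~\cite{Elkies}, which Granville~\cite{Granville} applied to quadratic twists. On the other hand, at each such prime all the rational points reduce to fixed points of one and the same automorphism, as in Beckmann~\cite{Beckmann}. If there are many points, they therefore crowd into few residue discs, and a determinant formed from them is divisible by a high power of the prime. Under \eqref{eq:few} the divisibility exceeds the size of the determinant, which must vanish. This is the determinant method of Bombieri--Pila~\cite{BP} and Heath-Brown~\cite{HB}. In its usual form one chooses an auxiliary modulus and pays for the number of residue classes. Here the twist supplies the modulus, and there is nothing to pay.

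We turn to the second part of Question~\ref{Q}. Let $Z^+(p)$ and $Z^-(p)$ be the surfaces that parametrize symplectic and anti-symplectic $p$-congruences; see \S\ref{sec:Z}.

\begin{theorem}\label{thm:BL}
Assume that $abc$ holds over $K$. The $K$-points are not Zariski dense in $Z^+(p)$ if $p\geq 29$, nor in $Z^-(p)$ if $p\geq 23$. In particular, for each prime $p\geq 29$ there is a non-zero polynomial $\Psi\in K[x,y]$ with $\Psi(j(E),j(E'))=0$ for all $p$-congruent $E,E'$ over~$K$.
\end{theorem}

Here the determinant is replaced by a form on $X(p)\times X(p)$ that vanishes to high order at pairs of fixed points. Its existence corresponds to the bigness of the canonical divisor minus the exceptional divisor on the resolution of $Z^\pm(p)$. Grivaux, Restrepo Velasquez and Rousseau~\cite{GRR} used that divisor to study curves on product-quotient surfaces, and Proposition~\ref{prop:pairs} is an arithmetic counterpart of their criterion. Campana~\cite{Campana} earlier derived non-density from $abc$ for certain surfaces with multiple fibres.

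Kani and Schanz~\cite{KS} conjecture that for $p\geq 23$ all curves of genus at most one on $Z^\pm(p)$ are Hecke curves, that is, parametrize isogenous pairs. Bakker and Tsimerman~\cite{BT} proved this for all $p$ above an absolute constant. For those $p$ the next statement gives the finiteness conjectured by Darmon~\cite{Darmon}, with a lower bound on $p$ that does not depend on $K$.

\begin{corollary}\label{cor:finite}
Assume that $abc$ holds over $K$. Let $p\geq 29$ be a prime such that all curves of geometric genus at most one on $Z^\pm(p)$ are Hecke curves. Then the $p$-congruent curves $E,E'$ over $K$ that are not isogenous over $\Kbar$ give only finitely many pairs $(j(E),j(E'))$.
\end{corollary}

We end with two applications. The first is a version of \cite[Corollary 1.6]{FM} that does not assume the Frey--Mazur conjecture.

\begin{corollary}\label{cor:Hasse}
Assume that $abc$ holds over $\Q$, and let $p\geq 23$ be a prime. The $j$-invariants of the curves $E/\Q$ with $X_E^-(p)(\Q)\neq\emptyset$ form a thin subset of $\Q$. If $p\equiv1\pmod 4$, then $X_E^-(p)$ violates the Hasse principle for every semistable $E$ with $j(E)$ outside this set.
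\end{corollary}

For the second, call two trinomials $x^n+ax+b$ equivalent if their coefficients are related by $(a,b)\mapsto(c^{n-1}a,c^nb)$ with $c\in\Q^\times$.

\begin{theorem}\label{thm:trinomials}
Assume that $abc$ holds over $\Q$, and let $n\geq 6$. For a number field $M$ of degree~$n$, the number of inequivalent trinomials $x^n+ax+b$ with $a,b\in\Q^\times$ that define $M$ is bounded in terms of $n$ alone.
\end{theorem}

We do not prove the Frey--Mazur conjecture, and the method does not reach $p=7$ or hyperelliptic curves (Remark~\ref{rem:limits}).

\subsection{Computations}
The only computation of any length is that of the continued fractions behind Table~\ref{table:beta}. It can be done by hand.

\section{Notation}\label{sec:notation}

Number fields are subfields of $\mathbb{C}$. We write $G_K=\Gal(\Kbar/K)$ and $\zeta_e=\exp(2\pi i/e)$.

For a finite place $w$ of a number field $L$, we write $\cO_w$ for the completed local ring and $\ord_w$ for the valuation with value group $\Z$. We put
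\[
 \nu_w:=\frac{\log N(w)}{[L:\Q]}.
\]
If $u$ is a finite place of a subfield of $L$, then $\sum_{w\mid u}e(w/u)\,\nu_w=\nu_u$.

The letter $X$ denotes a smooth, projective, geometrically connected curve over $K$ of genus $g\geq2$, and $\omega$ is its canonical bundle. Points $P_1,\dots,P_n\in X(\Kbar)$ are called \emph{$k$-independent} if the evaluation map $H^0(X_\Kbar,\omega^{k})\to\bigoplus_i\omega^k|_{P_i}$ is surjective.

The integers $e_\sigma$, $m_x(\sigma)$ and the sum $\Sigma(\sigma)$ are as in the introduction.

\section{Background on twists and on \texorpdfstring{$X(p)$}{X(p)}}\label{sec:background}

\subsection{Twists}
Let $G\subseteq\Aut(X_\Kbar)$ be a subgroup stable under $G_K$. By a \emph{cocycle} we mean a continuous map $\xi:G_K\to G$ with $\xi_{\tau\tau'}={}^\tau\xi_{\tau'}\circ\xi_\tau$. It determines a curve $X^\xi/K$ and an isomorphism $\iota:X^\xi_\Kbar\to X_\Kbar$ with $\xi_\tau={}^\tau\iota\circ\iota^{-1}$. Through $\iota$ we identify
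\begin{equation}\label{eq:points}
 X^\xi(K)=\{P\in X(\Kbar)\;:\;{}^\tau P=\xi_\tau(P)\text{ for all }\tau\in G_K\}.
\end{equation}
If $G=\Aut(X_\Kbar)$, then every twist of $X$ is of the form $X^\xi$.

\begin{lemma}\label{lem:fixed}
Let $y\in X(\Kbar)$ have stabilizer $I\subseteq G$. Let $\sigma\neq1$ be an element of $G$ with centralizer $C(\sigma)$, and let $1\leq m<e_\sigma$. The number of $x\in Gy\cap\Fix(\sigma)$ with $m_x(\sigma)=m$ is $\#C(\sigma)/\#I$ if $I$ contains a conjugate $\sigma'$ of $\sigma$ with $m_y(\sigma')=m$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
The point $\gamma y$ is counted exactly when $\gamma^{-1}\sigma\gamma$ is such an element $\sigma'$. As $I$ acts faithfully on the tangent line at $y$, there is at most one $\sigma'$. If it exists, it is obtained from $\#C(\sigma)$ elements $\gamma$.
\end{proof}

\subsection{The curve \texorpdfstring{$X(p)$}{X(p)}}
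Let $p\geq 7$ and $V=\Z/p\Z\times\mu_p$, with its standard pairing. The non-cuspidal points of $X(p)/\Q$ classify pairs $(E,\alpha)$, where $\alpha:V\to E[p]$ is an isomorphism that respects the pairings. An element $\gamma\in\SL(V)$ acts by $\alpha\mapsto\alpha\gamma^{-1}$, and $G=\SL(V)/\{\pm1\}\simeq\PSL_2(\F_p)$ is the full geometric automorphism group~\cite{BKX}. The quotient by $G$ is the $j$-line. There are three orbits with non-trivial stabilizers, and these have orders $2$, $3$ and $p$. Hence
\[
 \#G=\frac{p(p^2-1)}{2},\qquad 2g-2=\frac{(p^2-1)(p-6)}{12}.
\]

\begin{lemma}\label{lem:Xp}
Let $\sigma\neq1$ be an automorphism of $X(p)$ with a fixed point. Then $e_\sigma\in\{2,3,p\}$.
\begin{enumerate}[(a)]
\item If $e_\sigma=2$, then $\sigma$ has at most $(p+1)/2$ fixed points.
\item If $e_\sigma=3$, then each of the values $m_x(\sigma)=1,2$ occurs at most $(p+1)/6$ times.
\item If $e_\sigma=p$, then $x\mapsto m_x(\sigma)$ is a bijection from $\Fix(\sigma)$ onto a coset of $\F_p^{\times2}$ in $\F_p^\times$. The two conjugacy classes of elements of order $p$ give the two cosets.
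\end{enumerate}
In these three cases $\Sigma(\sigma)$ is at most $(p+1)/2$, $(p+1)/4$ and $\log p$, respectively.
\end{lemma}

\begin{proof}
In $\PSL_2(\F_p)$ the centralizers of elements of order $2$, $3$ and $p$ have orders $p\pm1$, $(p\pm1)/2$ and $p$. An element of order $p$ is conjugate to its $a$-th power if and only if $a\in\F_p^{\times 2}$. Now apply Lemma~\ref{lem:fixed}. For the last bound, sum $\frac1m\leq\log\frac{2m+1}{2m-1}$ over $1\leq m\leq(p-1)/2$.
\end{proof}

\subsection{The surfaces \texorpdfstring{$Z^\pm(p)$}{Z(p)}}\label{sec:Z}
For any $X$ and $G$, let $\theta$ be an automorphism of $G$ that commutes with $G_K$. Put
\[
 Z_\theta:=(X\times X)/\{(\sigma,\theta\sigma):\sigma\in G\},\qquad
 \cP_\theta:=\bigcup_\xi X^\xi(K)\times X^{\theta\circ\xi}(K)\subseteq(X\times X)(\Kbar),
\]
where $\xi$ runs over all cocycles. By \eqref{eq:points}, the set $\cP_\theta$ maps to $Z_\theta(K)$. The action on $X\times X$ is free outside a finite set, and a Galois-stable free orbit determines a cocycle once a point of it is chosen. So the image of $\cP_\theta$ omits only finitely many points of $Z_\theta(K)$.

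Now let $X=X(p)$. For $r\in\F_p^\times$, let $d_r$ be the automorphism $(a,\zeta)\mapsto(ra,\zeta)$ of $V$, and let $\theta$ be conjugation by $d_r$. We write $Z^+(p)$ for $Z_\theta$ when $r=1$, and $Z^-(p)$ when $r$ is a fixed non-square. In the second case $\theta$ exchanges the two classes of elements of order~$p$, so it is not inner.

Let $\psi:E[p]\to E'[p]$ be an isomorphism of $G_K$-modules. After scaling, $\psi$ raises the Weil pairing to the power $r$, for one of our two values of $r$. For fixed $E$, the pairs $(E',\psi)$ are the non-cuspidal $K$-points of the twist $X_E^\pm(p)$; see \cite[\S3]{FM}. Choose $\alpha$ for $E$ over $\Kbar$ and set $\xi_\tau=({}^\tau\alpha)^{-1}\alpha$. Then
\[
 (E,\alpha)\in X^\xi(K)\qquad\text{and}\qquad(E',\psi\alpha d_r^{-1})\in X^{\theta\circ\xi}(K).
\]
Thus every $p$-congruence gives an element of $\cP_\theta$ above $(j(E),j(E'))$.

\section{Preliminary results}\label{sec:prelim}

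In Sections~\ref{sec:prelim}--\ref{sec:pairs} we fix $X/K$ and $G$ as in Section~\ref{sec:background}. Implied constants may depend on these data, on the choices made below, and on parameters such as $k$, $n$ and $\eps$. \emph{They never depend on the cocycle or on the points.}

\subsection{A fixed model}
Apply Belyi's theorem \cite[\S12.3]{BG} to $X/G$ and the branch points of $X\to X/G$. This gives a finite $G$-invariant $K$-morphism $f:X\to\PP^1$ unramified outside $\{0,1,\infty\}$. Let $D$ be the reduced divisor $f^{-1}\{0,1,\infty\}$. By the Riemann--Hurwitz formula,
\begin{equation}\label{eq:RH}
 \omega(D)\simeq f^*\cO(1).
\end{equation}
Let $F/K$ be a finite Galois extension that contains $\zeta_{\#G}$ and over which the elements of $G$ and the points of $D$ are defined. Let $S$ be a finite set of places of $K$ containing the infinite places, those dividing $\#G$ and those ramified in $F$. For a place $w$ of an extension of~$K$, we write $w\notin S$ if it does not lie above $S$. After enlarging $S$, the following hold.
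\begin{enumerate}[(i)]
\item The curve $X_F$ has a smooth projective model $\cX$ over the $S$-integers of $F$, to which $f$ and the action of $G$ extend.
\item The points of $D$ extend to disjoint sections of $\cX$. Their union is the inverse image of the sections $0,1,\infty$, and $G$ acts freely on its complement.
\end{enumerate}
We give $\omega$ the metrics defined by $\cX$ outside $S$, and fixed bounded metrics above $S$. Let $h_\omega$ be the resulting height. Thus, for $P\in X(L)$ with $L\supseteq F$ and any non-zero $s\in\omega|_P$, the number $h_\omega(P)$ is a sum of local terms, and the term at $w\notin S$ is $\ord_w(s)\,\nu_w$.

\subsection{Reduction at ramified places}
Let $\xi$ be a cocycle. Its restriction to $G_F$ is an anti-homomorphism, and we let $L=L_\xi$ be the field fixed by its kernel. Then $[L:F]\leq\#G$ and $X^\xi(K)\subseteq X(L)$. For a place $w\notin S$ of $L$, let $e_w$ be its ramification index over~$F$, which is also its ramification index over $K$. Put
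\[
 W=W_\xi:=\{w\notin S: e_w>1\},\qquad \fn(\xi):=\sum_{w\in W}\nu_w.
\]
Let $w\in W$, with uniformizer $\varpi$. The inertia group at $w$ is tame, so it has a unique generator $\tau_w$ with $\tau_w(\varpi)/\varpi\equiv\zeta_{e_w}\pmod w$. We set $\sigma_w:=\xi_{\tau_w}$, an element of $G$ of order~$e_w$.

Let $P\in X(L)$ and $w\notin S$. If $P$ has the same reduction modulo $w$ as some $x\in D$, choose a formal parameter $z$ of $\cX_{\cO_w}$ along the section $x$ and put $i_w(P):=\ord_w z(P)\in\Z_{>0}\cup\{\infty\}$. Otherwise put $i_w(P):=0$.

\begin{lemma}\label{lem:local}
Let $P\in X^\xi(K)$ and $w\in W$. Then $P$ has the same reduction modulo $w$ as a unique $x\in\Fix(\sigma_w)$, and $i_w(P)\geq m_x(\sigma_w)$.
\end{lemma}

\begin{proof}
Inertia acts trivially on the residue field and ${}^{\tau_w}P=\sigma_w(P)$. So $\sigma_w$ fixes the reduction of $P$. By (ii), this is the reduction of a unique $x\in D$. The point $\sigma_w(x)\in D$ has the same reduction, hence $\sigma_w(x)=x$.

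We may assume $P\neq x$. Write $\zeta=\zeta_{e_w}$, $m=m_x(\sigma_w)$ and $i=i_w(P)$, and take $z$ defined over the completion of $F$. Then $z\circ\sigma_w\in\zeta^mz+z^2\cO_w[[z]]$, and therefore
\[
 \zeta^{i}\equiv\frac{\tau_w(z(P))}{z(P)}=\frac{z(\sigma_wP)}{z(P)}\equiv\zeta^m\pmod w.
\]
Thus $i\equiv m\pmod{e_w}$. As $i>0$ and $m<e_w$, we get $i\geq m$.
\end{proof}

In the situation of the lemma we write $m_w(P):=m_x(\sigma_w)$.

\subsection{An upper bound for heights}
The next lemma is our only use of \eqref{eq:abc}.

\begin{lemma}\label{lem:upper}
Assume that $abc$ holds over $K$, and let $0<\eps<1$. For every cocycle $\xi$ and every $P\in X^\xi(K)$,
\[
 (1-\eps)\,h_\omega(P)\leq\sum_{w\in W}\bigl(e_w-m_w(P)\bigr)\nu_w+O(1).
\]
In particular, $h_\omega(P)\leq 2\,\#G\cdot\fn(\xi)+O(1)$.
\end{lemma}

\begin{proof}
The sum is non-negative and $D$ is finite, so we may assume $P\notin D$. By \eqref{eq:points}, the value $t=f(P)$ lies in $K\setminus\{0,1\}$. Local heights relative to the effective divisor $D$ are bounded below at the places above $S$. So \eqref{eq:RH} gives
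\[
 h_\omega(P)+\sum_{w\notin S}i_w(P)\,\nu_w\leq h(t)+O(1).
\]
By (ii), $t$ reduces to $0$, $1$ or $\infty$ at $w\notin S$ if and only if $i_w(P)>0$. Since $\omega$ is ample, we also have $h(t)\leq c\,h_\omega(P)+O(1)$ for a fixed $c>0$. Applying \eqref{eq:abc} with $\eps/c$, we obtain
\[
 h(t)\leq\sum_{i_w(P)>0}e_w\,\nu_w+\eps\,h_\omega(P)+O(1).
\]
Hence $(1-\eps)h_\omega(P)\leq\sum_{i_w(P)>0}(e_w-i_w(P))\nu_w+O(1)$. The terms with $e_w=1$ are not positive, and the others are bounded by Lemma~\ref{lem:local}. For the last claim take $\eps=1/2$.
\end{proof}

\section{The case of many points}\label{sec:many}

We now bound heights from below. This step is unconditional.

\begin{lemma}\label{lem:det}
Fix $k,n\geq1$. Let $P_1,\dots,P_n\in X^\xi(K)$ be $k$-independent. For $w\in W$ and $x\in\Fix(\sigma_w)$, let $n_{w,x}$ be the number of the $P_i$ with the same reduction as $x$ modulo $w$. Then
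\[
 k\sum_{i=1}^nh_\omega(P_i)\;\geq\;\sum_{w\in W}\nu_w\sum_{x\in\Fix(\sigma_w)}m_x(\sigma_w)\binom{n_{w,x}}{2}-O(1).
\]
\end{lemma}

\begin{proof}
Fix a basis of $H^0(X_F,\omega^k)$ consisting of sections that extend to $\cX$. By independence, it contains elements $s_1,\dots,s_n$ for which
\[
 \Delta:=\det\bigl(s_j(P_i)\bigr)\in\omega^k|_{P_1}\otimes\dots\otimes\omega^k|_{P_n}
\]
is non-zero. By the product formula, $k\sum_ih_\omega(P_i)$ is the sum of the local terms of $\Delta$. The basis elements have bounded norm at the places above $S$, so
\[
 k\sum_ih_\omega(P_i)\geq\sum_{w\notin S}\ord_w(\Delta)\,\nu_w-O(1).
\]
Moreover, $\ord_w(\Delta)\geq0$ for all $w\notin S$.

Let $w\in W$ and $x\in\Fix(\sigma_w)$. Along $x$ we have $s_j=\varphi_j(z)\,dz^k$ with $\varphi_j\in\cO_w[[z]]$. Let $z_1,\dots,z_r$, where $r=n_{w,x}$, be the values of $z$ at the points $P_i$ that reduce to~$x$. These points give the rows $(\varphi_j(z_a))_j$ for $1\leq a\leq r$. Replace the $a$-th of these rows by the row of divided differences $(\varphi_j[z_1,\dots,z_a])_j$. The new entries lie in $\cO_w$, and the determinant has been divided by $\prod_{a<b}(z_b-z_a)$. By Lemma~\ref{lem:local}, each factor of this product has valuation at least $m_x(\sigma_w)$. Different $x$ involve disjoint sets of rows, so
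\[
 \ord_w(\Delta)\geq\sum_xm_x(\sigma_w)\binom{n_{w,x}}2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:many}
Assume that $abc$ holds over $K$. Let $k,n\geq1$ satisfy
\begin{equation}\label{eq:kn}
 n>\bigl(2k(e_\sigma-1)+1\bigr)\,\Sigma(\sigma)\qquad\text{for all }\sigma\in G\setminus\{1\}.
\end{equation}
Then there are only finitely many cocycles $\xi$ for which $X^\xi(K)$ contains $n$ points that are $k$-independent.
\end{proposition}

\begin{proof}
By \eqref{eq:kn}, there is $\delta>0$ such that every $\sigma\neq1$ with a fixed point satisfies
\[
 \frac{n^2}{2\Sigma(\sigma)}-n\Bigl(k(e_\sigma-1)+\frac12\Bigr)\geq\delta.
\]
Let $P_1,\dots,P_n\in X^\xi(K)$ be $k$-independent. Fix $w\in W$ and abbreviate $n_x=n_{w,x}$ and $m_x=m_x(\sigma_w)$. By Lemma~\ref{lem:local} we have $\sum_xn_x=n$. The Cauchy--Schwarz inequality gives $\sum_xm_xn_x^2\geq n^2/\Sigma(\sigma_w)$, and clearly $\sum_xm_xn_x\geq n$. Therefore
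\[
 \sum_xm_x\binom{n_x}{2}-k\sum_xn_x(e_w-m_x)
 =\frac12\sum_xm_xn_x^2+\Bigl(k-\frac12\Bigr)\sum_xm_xn_x-kne_w\;\geq\;\delta.
\]
Now sum the inequality of Lemma~\ref{lem:upper} over the $P_i$, multiply by $k$, and compare with Lemma~\ref{lem:det}. We find
\[
 \delta\,\fn(\xi)\leq\eps k\sum_ih_\omega(P_i)+O(1)\leq2\eps kn\,\#G\cdot\fn(\xi)+O(1).
\]
Taking $\eps<\delta/(2kn\,\#G)$ shows that $\fn(\xi)$ is bounded.

Thus $L_\xi/K$ has bounded degree and is unramified outside a fixed finite set of places. By Hermite's theorem there are finitely many possibilities for $L_\xi$. Each comes from finitely many cocycles, because $\xi$ is constant on the cosets $\tau G_{L_\xi}$.
\end{proof}

\begin{corollary}\label{cor:many}
Assume that $abc$ holds over $K$, and let $k,n$ satisfy \eqref{eq:kn}.
\begin{enumerate}[(a)]
\item If $n=\dim H^0(X,\omega^k)$, then $\#X^\xi(K)\leq k(2g-2)$ for all but finitely many $\xi$.
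\item If $k=1$ and $n$ is less than the gonality of $X_\Kbar$, then $\#X^\xi(K)<n$ for all but finitely many $\xi$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that no $n$ points of $X^\xi(K)$ are $k$-independent. In case (a), the evaluations at the points of $X^\xi(K)$ do not span the dual of $H^0(X_\Kbar,\omega^k)$. So a non-zero section of $\omega^k$ vanishes at all of them. In case (b), any $n$ distinct points of $X(\Kbar)$ satisfy $h^0(P_1+\dots+P_n)=1$, and so are $1$-independent by the Riemann--Roch theorem.
\end{proof}

\begin{corollary}\label{cor:bounded}
Assume that $abc$ holds over $K$ and that \eqref{eq:few} holds for all $\sigma\in G\setminus\{1\}$. Then $\#X^\xi(K)$ is bounded independently of $\xi$.
\end{corollary}

\begin{proof}
For $k\geq2$ we have $\dim H^0(X,\omega^k)=(2k-1)(g-1)$. By \eqref{eq:few}, this value of $n$ satisfies \eqref{eq:kn} once $k$ is large. Corollary~\ref{cor:many}(a) covers all but finitely many $\xi$. Each remaining set $X^\xi(K)$ is finite by Faltings' theorem~\cite{Faltings}.
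\end{proof}

\begin{remark}\label{rem:limits}
The curve $X(7)$ has $g-1=2$, and it has an automorphism of order $7$ with $(e_\sigma-1)\Sigma(\sigma)=21/2$. A hyperelliptic involution has $\Sigma(\sigma)=2g+2$. So \eqref{eq:few} fails in both cases.
\end{remark}

\section{The case of two points}\label{sec:pairs}

\subsection{A criterion for non-density}
Let $\theta$ be as in \S\ref{sec:Z}. For integers $1\leq m,m'<e$, consider the triangle
\[
 T_e(m,m'):=\{(a,a')\in\R_{\geq0}^2:\;(a+1)m+(a'+1)m'<2e\}.
\]
For $x,x'\in D$, let $T(x,x')$ be the union of the triangles $T_{e_\sigma}(m_x(\sigma),m_{x'}(\theta\sigma))$ over all $\sigma\neq1$ such that $\sigma$ fixes $x$ and $\theta\sigma$ fixes $x'$. It is empty if there is no such $\sigma$.

\begin{proposition}\label{prop:pairs}
Assume that $abc$ holds over $K$ and that
\begin{equation}\label{eq:area}
 \sum_{x,x'\in D}\area T(x,x')<(2g-2)^2.
\end{equation}
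Then $\cP_\theta$ is not Zariski dense in $X\times X$, and $Z_\theta(K)$ is not Zariski dense in $Z_\theta$.
\end{proposition}

\begin{proof}
Let $A$ be the left side of \eqref{eq:area}, and choose $\lambda>1$ with $\lambda^2A<(2g-2)^2$. We look for a section $s$ of $\omega^k\boxtimes\omega^k$ over $F$ whose expansion at each $(x,x')\in D\times D$ involves no monomial $z^az'^{a'}$ with $(a,a')\in\lambda k\,T(x,x')$. Here $z$ and $z'$ are formal parameters at $x$ and~$x'$. The permitted monomials are closed under multiplication by $z$ and $z'$, so the condition does not depend on the choice of these parameters. It amounts to $\lambda^2Ak^2+O(k)$ linear equations on a space of dimension $(2k-1)^2(g-1)^2$. Hence there is a solution $s\neq0$ for some~$k$. We fix it, and scale it so that it extends to $\cX\times\cX$.

Let $P\in X^\xi(K)$ and $P'\in X^{\theta\circ\xi}(K)$ satisfy $s(P,P')\neq0$. The cocycles $\xi$ and $\theta\circ\xi$ have the same $L$ and the same $W$, and the elements they attach to $w\in W$ are $\sigma_w$ and $\theta\sigma_w$. Let $x$ and $x'$ be the points given by Lemma~\ref{lem:local}, and put $m=m_w(P)$ and $m'=m_w(P')$. Every monomial $z^az'^{a'}$ in the expansion of $s$ at $(x,x')$ has $am+a'm'\geq\lambda k(2e_w-m-m')$. With parameters along the sections $x$ and $x'$, its coefficient lies in $\cO_w$. By Lemma~\ref{lem:local},
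\[
 \ord_w s(P,P')\geq\lambda k\bigl(2e_w-m_w(P)-m_w(P')\bigr).
\]
The other local terms of $s(P,P')$ are bounded below as in Lemma~\ref{lem:det}. Dividing by $k$ and then applying Lemma~\ref{lem:upper} to both points, we get
\begin{align*}
 h_\omega(P)+h_\omega(P')&\geq\lambda\sum_{w\in W}\bigl(2e_w-m_w(P)-m_w(P')\bigr)\nu_w-O(1)\\
 &\geq\lambda(1-\eps)\bigl(h_\omega(P)+h_\omega(P')\bigr)-O(1).
\end{align*}
Choose $\eps$ with $\lambda(1-\eps)>1$. Then $(P,P')$ has bounded height, and it has bounded degree. By Northcott's theorem, $s$ vanishes at all but finitely many elements of $\cP_\theta$. The claim about $Z_\theta$ follows from \S\ref{sec:Z}.
\end{proof}

\subsection{The areas}
Let $e$ be a prime and $1\leq q<e$. Let $T_{e,q}$ be the union of the triangles $T_e(m,m')$ with $m'\equiv qm\pmod e$. Expand
\[
 \frac eq=[b_1,\dots,b_r]:=b_1-\cfrac{1}{b_2-\cfrac1{\dots-1/b_r}}\quad(b_i\geq2),\qquad\text{and put}\qquad\beta(e,q):=\sum_{i=1}^r(b_i-2).
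\]
Define vectors $v_i=(m_i,m_i')$ by $v_0=(0,e)$, $v_1=(1,q)$ and $v_{i+1}=b_iv_i-v_{i-1}$. We use the following standard facts \cite[\S2.6]{Fulton}. The $m_i$ strictly increase and the $m_i'$ strictly decrease. The sequence ends with $v_r=(q',1)$ and $v_{r+1}=(e,0)$, where $qq'\equiv1\pmod e$. Finally, $m_{i+1}m_i'-m_im_{i+1}'=e$, so that $v_i,v_{i+1}$ is a basis of the lattice $m'\equiv qm\pmod e$.

\begin{lemma}\label{lem:area}
We have $\area T_{e,q}=2e\,\beta(e,q)+1+(q+q')/2\leq2e\,\beta(e,q)+e$. In particular, the areas of $T_{2,1}$, $T_{3,1}$ and $T_{3,2}$ are $2$, $8$ and $3$.
\end{lemma}

\begin{proof}
A lattice vector $v$ with positive coordinates is a non-negative integral combination of two consecutive $v_i$. So $v\geq v_i$ in each coordinate for some $1\leq i\leq r$, and then $T_e(v)\subseteq T_e(v_i)$. Write $|v_i|=m_i+m_i'$, and put $c_i=2e-|v_i|$ for $1\leq i\leq r$ and $c_0=c_{r+1}=0$. Then $T_{e,q}$ is the complement in $\R^2_{\geq0}$ of
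\[
 \Omega=\{u\in\R^2:\;u\cdot v_i\geq c_i\text{ for }0\leq i\leq r+1\}.
\]
For $0\leq i\leq r$, let $u_i$ be the point with $u_i\cdot v_i=c_i$ and $u_i\cdot v_{i+1}=c_{i+1}$. For $1\leq i\leq r$, the vector $u_i-u_{i-1}$ is orthogonal to $v_i$, and
\[
 (u_i-u_{i-1})\cdot v_{i-1}=b_ic_i-c_{i-1}-c_{i+1}=e\,\ell_i,\qquad \ell_i:=2(b_i-2)+\delta_{i,1}+\delta_{i,r}.
\]
Hence $u_i-u_{i-1}=\ell_i\,(-m_i',m_i)$. As $\ell_i\geq0$, the path $u_0,\dots,u_r$ is convex, and it is the part of the boundary of $\Omega$ that joins the two axes. The triangle with vertices $0,u_{i-1},u_i$ has area $c_i\ell_i/2$. The recursion telescopes to $\sum_i(b_i-2)|v_i|=2e-|v_1|-|v_r|$, and so
\[
 \area T_{e,q}=\sum_{i=1}^r(b_i-2)c_i+\frac{c_1+c_r}2=2e\,\beta(e,q)+\frac{|v_1|+|v_r|}{2}.\qedhere
\]
\end{proof}

Let $\beta^+(p)$ and $\beta^-(p)$ be the sums of $\beta(p,q)$ over the squares and over the non-squares $q\in\F_p^\times$, and put
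\[
 M(p):=\frac{(p^2-1)(p-6)^2}{144\,p}-\frac{29p+11}{36}.
\]

\begin{lemma}\label{lem:beta}
We have $\beta^+(p)<M(p)$ for $p\geq29$, and $\beta^-(p)<M(p)$ for $p\geq23$.
\end{lemma}

\begin{proof}
For $p\leq53$ this is read off from Table~\ref{table:beta}. We give the three closest cases in full. Since $\beta(p,q)=\beta(p,q')$, $\beta(p,1)=p-2$ and $\beta(p,p-1)=0$, it is enough to list one $q\neq\pm1$ from each pair of inverses:
\begin{align*}
 \beta^+(29)&=27+2(6+7+3+3+4+1)=75 && (q=4,5,7,9,16,23),\\
 \beta^-(29)&=2(13+9+4+3+1+2+1)=66 && (q=2,3,8,12,14,18,19),\\
 \beta^+(31)&=29+2(14+8+5+5+2+2+3)=107 && (q=2,4,5,7,10,14,18).
\end{align*}

Now let $p\geq59$. From $m_{i+1}>(b_i-1)m_i$ and $m'_{i+1}<m_i'$ we get
\[
 p=m_{i+1}m_i'-m_im_{i+1}'>(b_i-2)\,m_im_i'\qquad(1\leq i\leq r).
\]
Each of these vectors $v_i$ determines $q$ and $i$. Therefore
\[
 \frac{\beta^+(p)+\beta^-(p)}{p}\leq\sum_{mm'<p}\frac1{mm'}\leq\sum_{m<p}\frac{1+\log(p/m)}{m}\leq1+2\log p+\tfrac12\log^2p.
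\]
On the other hand, $M(p)/p\geq(p-6)^2/144-0.82$. At $p=59$ the first bound is less than $17.5$ and the second is greater than $18.6$. For $p\geq59$ the second has the larger derivative.
\end{proof}

\begin{table}[h!]
\centering
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline
$p$ & 23 & 29 & 31 & 37 & 41 & 43 & 47 & 53\\ \hline
$\beta^+(p)$ & 77 & 75 & 107 & 113 & 147 & 133 & 225 & 183\\ \hline
$\beta^-(p)$ & 20 & 66 & 50 & 94 & 94 & 126 & 70 & 170\\ \hline
$\lfloor M(p)\rfloor$ & 27 & 82 & 109 & 216 & 315 & 373 & 510 & 769\\ \hline
\end{tabular}
\vspace{3mm}
\caption{The values used in the proof of Lemma~\ref{lem:beta}.}\label{table:beta}
\end{table}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Corollary~\ref{cor:bounded} with $G=\Aut(X_\Kbar)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MAIN}]
Every twist of $X(p)$ comes from a cocycle with values in $G=\PSL_2(\F_p)$. By Faltings' theorem it suffices to prove the last assertion. In each case we check \eqref{eq:kn} by means of Lemma~\ref{lem:Xp}.

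Let $p=11$, so that $g=26$. Take $k=3$ and $n=125$. For $e_\sigma=11$ we have
\[
 \Sigma(\sigma)\leq1+\tfrac13+\tfrac14+\tfrac15+\tfrac19<1.9.
\]
For $e_\sigma=2,3,11$, the right side of \eqref{eq:kn} is at most $7\cdot6$, $13\cdot3$ and $61\cdot1.9$. These are less than $125$, so Corollary~\ref{cor:many}(a) gives the bound $150$.

Let $p=13$. Take $k=1$ and $n=g=50$. For $e_\sigma=13$ we have
\[
 \Sigma(\sigma)\leq1+\tfrac13+\tfrac14+\tfrac19+\tfrac1{10}+\tfrac1{12}<1.9.
\]
The right side of \eqref{eq:kn} is at most $3\cdot7$, $5\cdot3.5$ and $25\cdot1.9$ in the three cases. These are less than $50$, so Corollary~\ref{cor:many}(a) gives the bound $2g-2$.

Let $p\geq17$ and $k=1$. The right side of \eqref{eq:kn} is at most $(2p-1)\log p$, which is less than $g=1+(p^2-1)(p-6)/24$. So we again get the bound $2g-2$.

Finally, the gonality of $X(p)$ is at least $\frac7{800}\#G$ by Abramovich~\cite{Abramovich}. For $p\geq43$ this exceeds $2p\log p$. Hence Corollary~\ref{cor:many}(b) applies with $n=\lfloor(2p-1)\log p\rfloor+1\leq 2p\log p$.
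\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:congruent}]
Non-isomorphic curves that are $p$-congruent to $E$ give distinct $K$-points on the disjoint union of $X_E^+(p)$ and $X_E^-(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BL}]
We check \eqref{eq:area}. For $e\in\{2,3,p\}$ there are $\#G/e$ points $x$ of $X(p)$ with a stabilizer of order $e$. For such an $x$, let $\sigma$ be the generator of the stabilizer with $m_x(\sigma)=1$. The set $T(x,x')$ is empty unless $x'\in\Fix(\theta\sigma)$. In that case it equals $T_{e,q}$ with $q=m_{x'}(\theta\sigma)$. When $e=p$, Lemma~\ref{lem:Xp}(c) shows that $q$ runs once through the squares for $Z^+(p)$, and once through the non-squares for $Z^-(p)$. By Lemmas~\ref{lem:Xp} and~\ref{lem:area},
\begin{align*}
 \frac1{\#G}\sum_{x,x'}\area T(x,x')
 &\leq\frac12\cdot\frac{p+1}2\cdot2+\frac13\cdot\frac{p+1}6\cdot(8+3)+2\beta^\pm(p)+\frac{p-1}2\\
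 &=2\beta^\pm(p)+\frac{29p+11}{18}.
\end{align*}
Since $(2g-2)^2/\#G=(p^2-1)(p-6)^2/(72p)$, inequality \eqref{eq:area} holds when $\beta^\pm(p)<M(p)$. The first assertion now follows from Lemma~\ref{lem:beta} and Proposition~\ref{prop:pairs}. For the second, the pairs $(j(E),j(E'))$ lie in the images of the two sets $\cP_\theta$ under the finite map $j\times j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
By Theorem~\ref{thm:BL}, the Zariski closure of $Z^\pm(p)(K)$ consists of finitely many points and finitely many curves, each of which has infinitely many $K$-points. By Faltings' theorem these curves have geometric genus at most one. So they are Hecke curves, and the pairs on them are isogenous over $\Kbar$.
\end{proof}

\section{Counterexamples to the Hasse principle}

\begin{lemma}\label{lem:section}
Let $p\geq7$. No irreducible curve on $Z^-(p)$ has degree one over the $j$-line under the first projection.
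\end{lemma}

\begin{proof}
The inverse image of such a curve in $X(p)\times X(p)$ would be the graph of a morphism $\gamma:X(p)\to X(p)$ with $\gamma\circ\sigma=\theta(\sigma)\circ\gamma$ for all $\sigma\in G$. As $G$ fixes no point, $\gamma$ is not constant. As $g\geq2$, it is an automorphism, so $\gamma\in G$. Then $\theta$ is inner, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Hasse}]
For $p>7$ the curve $X_E^-(p)$ has no rational cusp \cite[Proposition~3.6]{FM}. So if it has a rational point, then $j(E)$ is the first projection of a point of $Z^-(p)(\Q)$. By Theorem~\ref{thm:BL}, that set lies in a finite union of points and geometrically irreducible curves over~$\Q$. By Lemma~\ref{lem:section}, each of these curves is either contracted by the projection or mapped with degree at least two. Hence the set of such $j(E)$ is thin. If $E$ is semistable and $p\equiv1\pmod4$, then $X_E^-(p)$ has a point over every completion of $\Q$ by \cite[Corollary~1.4]{FM}.
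\end{proof}

\section{The trinomials \texorpdfstring{$x^n+ax+b$}{x\^{}n+ax+b}}

Let $n\geq6$. Each equivalence class of trinomials with $ab\neq0$ contains exactly one of the form $x^n+tx+t$, namely the one with $t=a^n/b^{n-1}$. The map $x\mapsto t=-x^n/(x+1)$ has three branch points, with monodromy an $n$-cycle, an $(n-1)$-cycle and a transposition. Its geometric monodromy group is doubly transitive and contains a transposition, so it is $S_n$. Thus its Galois closure is a geometrically connected curve $X/\Q$ with an action of $G=S_n$, and
\[
 g-1=\frac{n!}{2}\Bigl(\frac12-\frac1n-\frac1{n-1}\Bigr)\geq\frac{n!}{15}.
\]

\begin{lemma}\label{lem:Sn}
Every $\sigma\neq1$ in $S_n$ satisfies \eqref{eq:few}.
\end{lemma}

\begin{proof}
We may assume that $\sigma$ has a fixed point on $X$. The number of letters fixed by $\sigma$ is then $0$, $1$ or $n-2$, and it determines the branch point below. So $\Fix(\sigma)$ lies in a single orbit, whose stabilizers have order at least $e=e_\sigma$. Let $c=n!/\#C(\sigma)$ be the size of the conjugacy class of $\sigma$. By Lemma~\ref{lem:fixed},
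\[
 (e-1)\Sigma(\sigma)\leq(e-1)^2\,\frac{\#C(\sigma)}{e}<\frac{(e-1)\,n!}{c}.
\]
It is therefore enough to show that $c\geq15(e-1)$. A transposition has $c=\binom n2\geq15$. Otherwise $\sigma$ is a product of disjoint $e$-cycles that fixes at most one letter, and $c$ is the product of the integers in $[1,n]$ that are not divisible by $e$. For $e=2,3,4,5$ this is at least $15$, $40$, $180$, $144$. For $e\geq6$ it is at least $(e-1)!\geq24(e-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trinomials}]
The action of $G_\Q$ on the embeddings of $M$ gives a homomorphism $\rho:G_\Q\to S_n$, and hence a cocycle $\xi_\tau=\rho(\tau)^{-1}$. Suppose that $x^n+tx+t$ defines $M$. Its roots are then indexed by the embeddings of $M$, and this ordering of the roots is a point of $X^\xi(\Q)$ above $t$. Distinct values of $t$ give distinct points. The theorem follows from Lemma~\ref{lem:Sn} and Corollary~\ref{cor:bounded}.
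\end{proof}

\end{document}
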